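# The Comon Rank Gap Can Be a Constant Fraction of the Generic Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Comon rank gap of a symmetric tensor is its symmetric rank minus its CP rank. We prove that, for every order $k\ge3$, the largest gap in $n$ variables is
$$\Theta(n^{k-1})$$
over $\mathbb Q$, $\mathbb R$ and $\mathbb C$. This is the order of the generic rank. For real third-order tensors of essential dimension at most $d$ and rank excess at most $e$, the largest gap is $\Theta(\min\{d^2,e\})$. Thus both upper bounds of Li are sharp up to constant factors. The main tool is a restriction theorem for Waring rank. Let a form of degree $k$ have rank at most $S$, with $S$ large, and restrict it to a general subspace whose dimension is a large constant times $S^{1/(k-1)}$. The restriction then has rank at least that of the form on some subspace of codimension at most $\varepsilon S$. We apply this to direct sums of a tensor built from a bipartite graph.

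## 1. Introduction

Let $\mathbb F$ be a subfield of $\mathbb C$ and let $T\in\mathrm{Sym}^k(\mathbb F^n)$. The *CP rank* $r_{\mathbb F}(T)$ is the least number of simple tensors whose sum is $T$. The *symmetric rank*, or *Waring rank*, $s_{\mathbb F}(T)$ is the least number of tensors $\lambda v^{\otimes k}$ whose sum is $T$. Following [10], we define the *Comon rank gap* by
$$\Delta_{\mathbb F}(T)=s_{\mathbb F}(T)-r_{\mathbb F}(T)\ge0 .$$
We write $d(T)$ for the essential dimension of $T$, that is, the rank of its first flattening. For real $T$, the *rank excess* is $e(T)=r_{\mathbb R}(T)-d(T)$.

Comon's conjecture asserted that the gap is always zero. It holds in several ranges of small rank [4, 7, 10]. Shitov [15] introduced the method of adjoined slices to refute it, although his original example was later found to contain an error. Real counterexamples of orders four and six appear in [16, 18], and counterexamples of order three in [17]. Lovitz [12] gave a cubic in $27$ variables with ranks $55$ and $56$. Li [11] showed that two and three copies of this cubic have gaps two and three. To our knowledge, three is the largest gap established in the literature.

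In the other direction, Li [10] proved that real third-order tensors satisfy
$$\Delta_{\mathbb R}(T)\le 9e(T),\qquad \Delta_{\mathbb R}(T)\le \frac{d(T)^2+d(T)+6}{4}\quad\text{if } d(T)\ge19. \tag{1.1}$$
He asked how large the gap can be in terms of $d(T)$ and $e(T)$, and whether it is bounded by an absolute constant. The results above leave a wide range open:

$$\textit{Is the largest gap bounded, linear in the dimension, or as large as the rank itself can be?} \tag{1.2}$$

Direct sums of a fixed counterexample cannot decide this, since their ranks are linear in the number of variables. Flattenings and other rank methods also give only linear lower bounds for cubics [5]. A quadratic gap requires a quadratic lower bound on Waring rank that is accurate enough to exceed the CP rank.

In this paper we show that the third alternative in (1.2) holds, in every order. Theorem 3.1 gives rational tensors whose symmetric rank exceeds their CP rank by a fixed factor, at every sufficiently large scale up to a constant fraction of the generic Waring rank. The latter is asymptotic to $n^{k-1}/k!$ by [1]. Corollary 3.7 deduces that both bounds in (1.1) have the correct order.

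The tensors are sums $\sum_{t=1}^N f\circ\varphi_t$, where $f$ is a fixed form and $\varphi_1,\dots,\varphi_N$ are general linear maps from one $n$-dimensional space. We prove that the direct sum of $N$ copies of $f$ has a gap linear in $N$. We then prove that this gap survives the passage to $n=O(N^{1/(k-1)})$ variables. The second step follows from Theorem 3.4, which applies to arbitrary forms. Earlier restriction theorems for tensor ranks [2, 8] concern coordinate restrictions and lose at least a constant factor, which would erase the gap here.

Several ingredients come from earlier work. Adjoined slices, their analysis by substitution, and the proposal to use direct sums are due to Shitov [15]. Condition (S2) in Section 5 is the first case in the proof of Lovitz's Theorem 3.2 [12], and Li [11] verified it for Lovitz's cubic. The idea of gluing copies along a common vector is also taken from [12]. The pigeonhole argument in Section 4 is an algebraic analogue of conditioning arguments for entropy, such as that in [13].

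Section 2 fixes notation and recalls two standard lemmas. Section 3 states the main theorems with their supporting propositions. Section 4 proves the restriction theorem. Section 5 constructs $f$, and Section 6 bounds the rank of its direct sums and completes the proof. Section 7 records what remains open.

## 2. Preliminaries

### 2.1. Ranks and forms

Vector spaces are finite-dimensional and, unless stated otherwise, complex. We write $s=s_{\mathbb C}$. The order $k\ge3$ is fixed, and constants in $O(\cdot)$ and $\Theta(\cdot)$ depend only on $k$.

We identify $\mathrm{Sym}^k(V)\subseteq V^{\otimes k}$ with the forms of degree $k$ on $V^*$. Juxtaposition denotes the symmetrized product, and $[\mu]h$ is the coefficient of a monomial $\mu$ in $h$. For $v\in V$ and $w\in\mathrm{Sym}^{k-1}(V)$, the tensor $v\otimes_jw$ has $v$ in position $j$ and $w$ in the other positions. Thus $k\,vw=\sum_jv\otimes_jw$.

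For a form $H$, we also write $H(\xi_1,\dots,\xi_k)$ for its polarization, extended linearly to symmetric products of vectors. The sum of $N$ copies of $f$ in disjoint sets of variables is $f^{\oplus N}$. Linear substitutions do not increase either rank.

### 2.2. Strength and spaces of linear maps

The *strength* of a form $H$ is the least $\sigma$ such that $H=\sum_{i=1}^\sigma g_ih_i$ with forms $g_i,h_i$ of positive degree. The first lemma is a version of the relation between strength and singularities due to Schmidt [14] and Kazhdan, Lampert and Polishchuk [9].

**Lemma 2.1 (Critical points and strength).** *Let $\Psi$ be a polynomial of degree at most $k$ on a vector space, and let $H$ be its part of degree $k$. If $\{d\Psi=0\}$ has an irreducible component of codimension $\sigma$, then $H$ has strength at most $(k-1)\sigma$.*

*Proof.* Translate a smooth point of the component to the origin. This does not change $H$. The polynomial $\Psi$ is constant on the component, and we subtract that constant. Near the origin the component is defined by holomorphic functions $g_1,\dots,g_\sigma$ with independent differentials. Hence $\Psi=\sum_ig_ih_i$ locally, and $d\Psi(0)=0$ forces $h_i(0)=0$. Comparing Taylor terms of degree $k$ gives
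$$H=\sum_{i=1}^{\sigma}\sum_{j=1}^{k-1}g_i^{(j)}h_i^{(k-j)},$$
where superscripts denote homogeneous components. ∎

The second lemma goes back to Flanders [6].

**Lemma 2.2 (Maps of maximal rank).** *If $\mu_0$ has maximal rank in a linear space of linear maps, then $\mu(\ker\mu_0)\subseteq\operatorname{im}\mu_0$ for every $\mu$ in that space.*

*Proof.* Otherwise $\mu_0+\tau\mu$ has larger rank than $\mu_0$ for small $\tau\ne0$. ∎

## 3. Main results

### 3.1. The size of the gap

**Theorem 3.1 (A proportional gap at every scale).** *For every $k\ge3$ there are constants $c_k>0$ and $R_k$ with the following property. For all positive integers $n,R$ with $R_k\le R\le c_kn^{k-1}$, there is $T\in\mathrm{Sym}^k(\mathbb Q^n)$ such that*
$$r_{\mathbb Q}(T)\le R,\qquad s_{\mathbb C}(T)\ge(1+c_k)R .$$

The theorem follows from two propositions. The first produces a gap in a large number of variables.

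**Proposition 3.2 (Direct sums).** *For every $k\ge3$ there are a rational form $f$ of degree $k$, an integer $A$ and a constant $\eta>0$ such that $r_{\mathbb Q}(f)\le A$ and*
$$s(f^{\oplus N})\ge(A+\eta)N\qquad\text{for all }N\ge1 .$$

The second reduces the number of variables.

**Proposition 3.3 (General sums).** *Let $f$ be a form of degree $k$ on $E_0$, and let $\lambda>0$ satisfy $s(f^{\oplus N})\ge\lambda N$ for all $N$. For every $\varepsilon>0$ there are $c>0$ and $N_0$ such that, whenever $N_0\le N\le cn^{k-1}$,*
$$s\Big(\sum_{t=1}^Nf\circ\varphi_t\Big)\ge(\lambda-\varepsilon)N$$
*for all tuples of linear maps $\varphi_t:\mathbb C^n\to E_0$ in a nonempty Zariski open set.*

### 3.2. General restrictions

Proposition 3.3 is a consequence of the second main theorem. Put $\theta=1/\big((k-1)2^{k-3}\big)$.

**Theorem 3.4 (Restriction theorem).** *Let $F$ be a form of degree $k$ on $E$ with $s(F)\le S$, where $S\ge1$. Suppose that $s(F\circ\varphi)\le q$ for a Zariski dense set of linear maps $\varphi:\mathbb C^n\to E$. Then there is a subspace $E'\subseteq E$ with*
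$$s(F|_{E'})\le q,\qquad \operatorname{codim}E'=O\Big(S\Big(\frac{S^{1/(k-1)}}{n}+S^{-\theta}\Big)\Big).$$

The scale $n\asymp S^{1/(k-1)}$ is optimal, because every form in $n$ variables has rank $O(n^{k-1})$. Passing to a subspace is also necessary. The cubic $x(y_1^2+\dots+y_M^2)$ has rank greater than $M$, but its restrictions to $n$ variables have rank at most $3n$.

The theorem is proved in two steps.

**Proposition 3.5 (Lifting up to small strength).** *Under the hypotheses of Theorem 3.4, there are a subspace $E_1\subseteq E$ of codimension $O(S^{k/(k-1)}/n)$ and a form $G$ on $E_1$ such that $s(G)\le \min\{q,S\}$ and $F|_{E_1}-G$ has strength $O(S^{(k-2)/(k-1)})$.*

**Proposition 3.6 (From small strength to a subspace).** *Let $\sigma,S>0$. A form of degree $k$ with strength at most $\sigma$ and Waring rank at most $S$ vanishes on a subspace of codimension $O\big(S(\sigma/S)^{1/2^{k-3}}\big)$.*

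### 3.3. Sharp orders of growth

**Corollary 3.7.**

(i) *For every subfield $\mathbb F\subseteq\mathbb C$, every $k\ge3$ and all sufficiently large $n$,*
$$\max\{\Delta_{\mathbb F}(T):T\in\mathrm{Sym}^k(\mathbb F^n)\}=\Theta(n^{k-1}).$$

(ii) *For real symmetric third-order tensors and all sufficiently large $d$ and $e$,*
$$\max\{\Delta_{\mathbb R}(T):d(T)\le d,\ e(T)\le e\}=\Theta(\min\{d^2,e\}).$$

*Proof.* A rational tensor satisfies $r_{\mathbb F}\le r_{\mathbb Q}$ and $s_{\mathbb F}\ge s_{\mathbb C}$. Hence the tensor in Theorem 3.1 has $\Delta_{\mathbb F}(T)\ge c_kR$.

For (i), take $R=\lfloor c_kn^{k-1}\rfloor$. For the upper bound, every tensor is a sum of $n^{k-1}$ simple tensors, and the symmetrization of a simple tensor is a linear combination of $2^{k-1}$ powers.

For (ii), take $n=d$ and $R=\lfloor\min\{c_3d^2,e\}\rfloor$, and note that $e(T)\le r_{\mathbb R}(T)\le R$. The upper bound follows from (i) and the first inequality in (1.1). ∎

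## 4. The restriction theorem

This section proves Propositions 3.5 and 3.6, and then Theorem 3.4 and Proposition 3.3.

### 4.1. A general decomposition of a general restriction

Assume the hypotheses of Theorem 3.4. If $q\ge S$, Proposition 3.5 holds with $E_1=E$ and $G=F$. So assume $q<S$. The form $F$ factors through a quotient of $E$ of dimension at most $S$. Both the hypothesis and the conclusion are compatible with this quotient, so we may assume $M:=\dim E\le S$. Put
$$a_0=\big\lceil(2(k-1)!\,S)^{1/(k-1)}\big\rceil .$$
If $n<4a_0$, then $M\le4a_0S/n$ and we may take $E_1=0$. So assume $n\ge4a_0$.

On $\mathcal E=E\oplus\mathbb C^q$, which has dimension at most $2S$, define
$$H(p,e)=F(p)-e_1^k-\dots-e_q^k .$$
Consider the variety of tuples $(y_1,\dots,y_n)\in\mathcal E^n$ such that $H$ vanishes on their span. Write $p_a$ for the $E$-component of $y_a$. A tuple $(p_1,\dots,p_n)$ lifts to this variety exactly when the form $F(\sum_ax_ap_a)$ has Waring rank at most $q$. By hypothesis, some irreducible component $\mathcal X$ therefore projects dominantly to $E^n$. The connected group $\mathrm{GL}_n$ acts by linear recombination of the $y_a$, and so preserves $\mathcal X$.

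Fix coordinates, and let $K_0\subset\mathbb C$ be a countable algebraically closed field over which $F$ and $\mathcal X$ are defined. Choose a *generic point* $y=(y_1,\dots,y_n)\in\mathcal X$, meaning that every polynomial over $K_0$ vanishing at $y$ vanishes on $\mathcal X$. By dominance, the coordinates of $p_1,\dots,p_n$ are algebraically independent over $K_0$. Put
$$K_a=K_0(y_1,\dots,y_a),\qquad d_a=\operatorname{trdeg}(K_a/K_{a-1}).$$
The numbers $d_a$ lie in $[0,2S]$ and do not depend on the generic point.

For $\gamma\in\mathrm{GL}_n(\mathbb Q)$, the point $\gamma y$ is again generic. After clearing denominators, this gives the following property for $0\le a<n$.

> $(*)$ A polynomial over $K_a$ that vanishes at $y_{a+1}$ also vanishes at $y_b$ and at $y_{a+1}+\tau y_b$, for all $b>a+1$ and $\tau\in\mathbb Q$.

**Lemma 4.1 (Conditional spans).** *For $1\le a<n$, let $L_a$ be the smallest linear subspace of $\mathcal E$ that is defined over $K_a$ and contains $y_{a+1}$. Then:*

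(i) $\dim L_a\le d_a$;

(ii) $H(\xi,y_{b_1},\dots,y_{b_{k-1}})=0$ *for $\xi\in L_a$ and $b_1,\dots,b_{k-1}\le a$;*

(iii) *the projection of $L_a$ to $E$ has codimension at most $aq/(n-a)$.*

*Proof.* (i) Let $I$ be the ideal of polynomials over $K_{a-1}$ that vanish at $y_a$. The tangent space
$$\{\xi\in\mathcal E:dP(y_a)\xi=0\text{ for all }P\in I\}$$
is defined over $K_a$. In characteristic zero its dimension is $\operatorname{trdeg}(K_a/K_{a-1})=d_a$. By $(*)$, we have $P(y_a+\tau y_{a+1})=0$ for all $P\in I$ and $\tau\in\mathbb Q$. So the tangent space contains $y_{a+1}$, and hence $L_a$.

(ii) These are linear equations over $K_a$, and $y_{a+1}$ satisfies them.

(iii) Let $M'$ be the dimension of the projection. The projection is defined over $K_a$ and, by $(*)$, contains $p_{a+1},\dots,p_n$. Therefore
$$nM\le\operatorname{trdeg}\big(K_a(p_{a+1},\dots,p_n)/K_0\big)\le a(M+q)+(n-a)M' .$$
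This rearranges to $(n-a)(M-M')\le aq$. ∎

By (iii), the space $L_a$ has a large projection when $a$ is small compared with $n$. The next lemma finds a small $a$ for which $H$ is highly degenerate on $L_a$.

**Lemma 4.2 (Small strength on a conditional span).** *For some $a\in[a_0,2a_0)$ and some generic point, $H|_{L_a}$ has strength $O(S^{(k-2)/(k-1)})$.*

*Proof.* Since $d_{a_0}-d_{2a_0}\le2S$, there is $a\in[a_0,2a_0)$ with
$$d_a-d_{a+1}\le2S/a_0 .$$

The space of forms $\Gamma$ of degree $k-1$ in $a+1$ variables has dimension greater than $a^{k-1}/(k-1)!\ge2S$. Hence the linear map
$$\Gamma\longmapsto H\big(\,\cdot\,,\Gamma(y_1,\dots,y_{a+1})\big)\in\mathcal E^*$$
kills some $\Gamma\ne0$. Apply an element of $\mathrm{GL}_{a+1}(\mathbb Q)$ to $y_1,\dots,y_{a+1}$ so that the $(k-1)$st power of the last variable has nonzero coefficient in $\Gamma$. The new point is still generic. After scaling, the relation reads
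$$H(\,\cdot\,,y_{a+1}^{k-1})+\sum_{i=1}^{k-1}H(\,\cdot\,,y_{a+1}^{k-1-i}v_i)=0, \tag{4.1}$$
where $v_i$ is a form of degree $i$ in $y_1,\dots,y_a$.

On $L_a$, define
$$\Psi(\xi)=\frac1kH(\xi^k)+\sum_{i=1}^{k-2}\frac1{k-i}H(\xi^{k-i}v_i).$$
By Lemma 4.1(ii), the term $i=k-1$ of (4.1) vanishes on $L_a$. So (4.1) says that $y_{a+1}$ is a critical point of $\Psi$.

Let $K'$ be obtained from $K_a$ by adjoining the coefficients of $v_1,\dots,v_{k-2}$. There are at most $(a+1)^{k-2}$ of them. The critical set of $\Psi$ is defined over $K'$ and contains $y_{a+1}$. Its dimension is therefore at least
$$\operatorname{trdeg}\big(K'(y_{a+1})/K'\big)\ge d_{a+1}-(a+1)^{k-2}.$$
By Lemma 4.1(i), its codimension in $L_a$ is at most
$$d_a-d_{a+1}+(a+1)^{k-2}\le\frac{2S}{a_0}+(2a_0)^{k-2}=O(S^{(k-2)/(k-1)}).$$
The part of $\Psi$ of degree $k$ is $H|_{L_a}/k$, so Lemma 2.1 applies. ∎

*Proof of Proposition 3.5.* Take $L_a$ from Lemma 4.2, and let $E_1$ be its projection to $E$. Since $a<2a_0\le n/2$, Lemma 4.1(iii) gives $\operatorname{codim}E_1\le4a_0S/n$. Choose a linear section $p\mapsto(p,\Lambda p)$ of $L_a\to E_1$, and put
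$$G(p)=\sum_{i=1}^q(\Lambda p)_i^k .$$
Then $F|_{E_1}-G$ is a restriction of $H|_{L_a}$, and so has the asserted strength. ∎

### 4.2. Forms of small strength and small Waring rank

*Proof of Proposition 3.6.* Call the form $H$. It vanishes on a subspace of codimension at most $S$, so we may assume $\sigma<S$. Write $H$ as a sum of at most $\sigma$ products, and restrict to the common kernel $X$ of the linear factors that occur. This costs codimension at most $\sigma$. If $k=3$, then $H|_X=0$ and we are done.

Let $k\ge4$, and argue by induction on $k$. On $X$, all remaining factors have degree at least two. So for each $y\in X$, the derivative $\partial_y(H|_X)$ has strength at most $2\sigma$ and Waring rank at most $S$. By induction, it vanishes on a subspace $X_y\subseteq X$ of codimension at most
$$\sigma_1=C\,S(\sigma/S)^{1/2^{k-4}},$$
where $C>0$ depends only on $k$. Put $j=\lceil\sqrt{S/\sigma_1}\,\rceil$.

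Write $H|_X=\sum_{\alpha=1}^{S'}\lambda_\alpha^k$ with $S'\le S$, and define
$$\xi*\xi'=\big(\lambda_\alpha(\xi)\lambda_\alpha(\xi')\big)_\alpha\in\mathbb C^{S'} .$$
The form $H(\xi,\xi',\cdot,\dots,\cdot)$ on $X$ is a linear function of $\xi*\xi'$. Choose $y_1,\dots,y_j\in X$ successively, so that $y_i$ maximizes the rank of
$$X\longrightarrow\mathbb C^{S'}\Big/\sum_{l<i}y_l*X,\qquad\xi\longmapsto y_i*\xi .$$
These ranks have sum at most $S$. So for some $i$, the kernel $X_0$ of this map has codimension at most $S/j$. Lemma 2.2 gives
$$X*X_0\subseteq\sum_{l\le i}y_l*X. \tag{4.2}$$

Put $X'=X_0\cap X_{y_1}\cap\dots\cap X_{y_i}$ and $H'=H|_{X'}$. For $l\le i$, the map $v\mapsto H(y_l,v,\cdot,\dots,\cdot)|_{X'}$ on $X$ kills $X_{y_l}$, and so has rank at most $\sigma_1$. By (4.2), the forms $H'(\xi,\xi',\cdot,\dots,\cdot)$ with $\xi,\xi'\in X'$ span a space of dimension at most $j\sigma_1$.

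Now choose $v\in X'$ so that the map $\xi\mapsto H'(v,\xi,\cdot,\dots,\cdot)$ has maximal rank. Its kernel $X''$ has codimension at most $j\sigma_1$ in $X'$. For $\xi\in X''$, Lemma 2.2 gives $v'\in X'$ with
$$H'(\xi,\xi,\cdot,\dots,\cdot)=H'(v,v',\cdot,\dots,\cdot).$$
Hence $H'(\xi)=H'(v,v',\xi,\dots,\xi)=0$, because $\xi$ lies in the kernel. Thus $H$ vanishes on $X''$. The total codimension is at most
$$\sigma+S/j+2j\sigma_1\le\sigma+3\sqrt{S\sigma_1}+2\sigma_1=O\big(S(\sigma/S)^{1/2^{k-3}}\big).\qquad∎$$

### 4.3. Assembly

*Proof of Theorem 3.4.* The form $F|_{E_1}-G$ of Proposition 3.5 has Waring rank at most $2S$ and strength $O(S^{1-1/(k-1)})$. By Proposition 3.6, it vanishes on a subspace $E'$ of codimension $O(S^{1-\theta})$ in $E_1$. On $E'$ we have $F=G$, so $s(F|_{E'})\le q$. ∎

*Proof of Proposition 3.3.* Put $B=s(f)\ge\lambda$, and assume $\varepsilon<\lambda$. Let $F=f^{\oplus N}$, a form on $E=E_0^N$, and let $S=BN$. Choose $c$ and $N_0$ so that the codimension bound in Theorem 3.4 is at most $\varepsilon N/(2B)$ whenever $N_0\le N\le cn^{k-1}$.

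Let $q$ be the largest integer less than $(\lambda-\varepsilon)N$, and suppose that $s(F\circ\varphi)\le q$ on a Zariski dense set. Then $s(F|_{E'})\le q$ for a subspace $E'$ of codimension $j\le\varepsilon N/(2B)$.

The space $E/E'$ is spanned by the images of some $j$ of the $N$ blocks. So $E'$ projects onto the sum of the other $N-j$ blocks. Composing $F$ with a section of this projection gives $f^{\oplus(N-j)}$ plus $j$ linear substitutions of $f$. Hence
$$\lambda(N-j)\le q+jB .$$
This gives $q\ge\lambda N-2Bj\ge(\lambda-\varepsilon)N$, a contradiction. ∎

**Remark 4.3.** Proposition 3.3 applies to any lower bound for direct sums. For example, $s(\sum_{t\le N}x_t^{k-1}y_t)=kN$ by [3]. Hence, for $N_0\le N\le cn^{k-1}$, a general sum of $N$ forms $\ell^{k-1}\ell'$ in $n$ variables has Waring rank at least $(k-\varepsilon)N$. Its border rank is at most $2N$.

## 5. A seed tensor in every order

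Let $V$ be a vector space with a fixed basis, which defines its rational points. Let $W\subseteq\mathrm{Sym}^{k-1}(V)$ be spanned by powers of rational vectors, and let $g\in\mathrm{Sym}^k(V)$ be rational. Put
$$\mathcal N=\sum_{j=1}^kV\otimes_jW .$$
We call $(V,W,g)$ a *seed* if the following conditions hold.

**(S1)** There are rational vectors $a,b$ with $g-a\otimes b^{\otimes(k-1)}\in V\otimes W$.

**(S2)** The affine space $g+\mathcal N$ does not contain zero. The factors of any rank-one tensor in $g+\mathcal N$ span a plane $P$ with $W\cap\mathrm{Sym}^{k-1}(P)=0$.

**Proposition 5.1.** *A seed exists for every $k\ge3$.*

### 5.1. The construction

Take a simple $k$-regular bipartite graph without cycles of length four. For instance, take two copies of $(\mathbb Z/3)^k$ and join $u$ on the left to $u+e_1,\dots,u+e_k$ on the right. Form the disjoint union of five copies of this graph. In the $l$th copy, mark one right vertex $o_l$.

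An edge is *special* if it meets a marked vertex, and *ordinary* otherwise. Let $\mathcal A$ be the set of special edges, and let $\mathcal A_l$ consist of those in copy $l$.

The basis of $V$ consists of all the edges and one further vector $b$. Thus $V=\mathbb Cb\oplus Y_1\oplus\dots\oplus Y_5$, where $Y_l$ is spanned by the edges of copy $l$. For an unmarked vertex $\nu$, let $M_\nu$ be the product of its $k$ edges, and put
$$g=\sum_{\nu\text{ unmarked}}M_\nu .$$

To each edge $x$, with left endpoint $\nu$ and right endpoint $\nu'$, attach two coprime monomials of degree $k-1$:
$$\mu_x=M_\nu/x,\qquad \mu_x'=\begin{cases}M_{\nu'}/x,&x\text{ ordinary},\\ b^{k-1},&x\text{ special}.\end{cases}$$
Let $V_x$ be the span of the variables occurring in $\mu_x\mu_x'$, and define
$$W_x=\{w\in\mathrm{Sym}^{k-1}(V_x):[\mu_x]w=[\mu_x']w\},\qquad W=\sum_xW_x .$$

**Lemma 5.2 (Spanning by powers).** *The space $W$ is spanned by powers of rational vectors, and* (S1) *holds.*

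*Proof.* For $\ell\in V_x$, the condition $\ell^{k-1}\in W_x$ is one equation of degree $k-1$ in the coordinates of $\ell$. Its two terms are coprime, and it has degree one in each coordinate belonging to $\mu_x$. So it is irreducible, and its rational solutions are Zariski dense among its solutions. Any form of degree $k-1$ vanishing at these solutions is a scalar multiple of the equation. By duality, their powers span the hyperplane $W_x$.

Next, $g=\frac1k\sum_xx\otimes\partial_xg$. For ordinary $x$, we have $\partial_xg=\mu_x+\mu_x'\in W$. For special $x$, we have $\partial_xg=\mu_x\in W-b^{k-1}$. So (S1) holds with $a=-\frac1k\sum_{x\in\mathcal A}x$. ∎

### 5.2. Test functionals

We use two properties of the spaces $V_x$.

**(G1)** If $V_x$ contains two distinct edges with a common vertex, then $x$ meets that vertex. This holds because the graph is simple and has no triangles.

**(G2)** If $V_x$ contains a special edge $z$, then it contains neither $b$ nor any variable of $\mu_{z'}$ for a special edge $z'\ne z$.

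To see (G2), note that $x$ must be an ordinary edge at the left endpoint of $z$. So $b\notin V_x$. A variable of $\mu_{z'}$ lying in $V_x$ would form a cycle of length four with $x$, $z$ and $z'$.

Let $\epsilon(\nu)$ be $1$ for left vertices and $-1$ for right vertices. For $1\le l\le5$, define a linear functional on $\mathrm{Sym}^k(V)$ by
$$\Phi_l=\sum_{\substack{\nu\text{ in copy }l\\ \nu\ne o_l}}\epsilon(\nu)[M_\nu]+\sum_{z\in\mathcal A_l}\Big(\sum_{z'\in\mathcal A\setminus\{z\}}[z\mu_{z'}]-[zb^{k-1}]\Big).$$
The monomials listed here are distinct. For $z\in\mathcal A_l$, the product $z\mu_z$ is the monomial $M_\nu$ of a left vertex. Hence
$$\Phi_l(z\mu_{z'})=1,\quad\Phi_l(z\mu'_{z'})=-1\qquad(z\in\mathcal A_l,\ z'\in\mathcal A). \tag{5.1}$$

**Lemma 5.3 (Test functionals).** *For every $l$, we have $\Phi_l(g)=1$ and $\Phi_l(VW)=0$.*

*Proof.* Each copy has equally many left and right vertices, so $\Phi_l(g)=-\epsilon(o_l)=1$.

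Fix a variable $v$ and an edge $x$. Suppose that $\Phi_l(v\mu)\ne0$ for a monomial $\mu\in\mathrm{Sym}^{k-1}(V_x)$. It suffices to show that $\mu\in\{\mu_x,\mu_x'\}$ and that $\Phi_l(v\mu_x)=-\Phi_l(v\mu_x')$.

Suppose first that $v\mu=M_\nu$. Then $\mu$ contains two edges at $\nu$, so $x$ meets $\nu$ by (G1). Since $x\notin V_x$, we have $v=x$ and $\mu\in\{\mu_x,\mu_x'\}$. If $x$ is ordinary, the two values are the opposite signs of its endpoints. If $x$ is special, apply (5.1).

Otherwise, $v\mu$ equals $z\mu_{z'}$ or $zb^{k-1}$, with $z\in\mathcal A_l$ and $z'\ne z$. By (G2), the variable $z$ does not divide $\mu$, so $v=z$. If $\mu=\mu_{z'}$, then (G1) and $x\notin V_x$ give $x=z'$. If $\mu=b^{k-1}$, then $x$ is special. In both cases $\mu\in\{\mu_x,\mu_x'\}$, and (5.1) applies. ∎

### 5.3. Binary representatives

**Lemma 5.4 (Binary representatives).** *Let $P\subseteq V$ have dimension at most two, and suppose that $h\in\mathrm{Sym}^k(P)$ satisfies $h-g\in VW$. Then $\dim P=2$ and $W\cap\mathrm{Sym}^{k-1}(P)=0$.*

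*Proof.* By Lemma 5.3, $\Phi_l(h)=1$ for every $l$. Let $D_l\subseteq P^*$ be spanned by the restrictions of the coordinate functionals of $Y_l$. Every monomial in $\Phi_l$ involves a variable of $Y_l$, so $D_l\ne0$. Choose $0\ne p_l\in D_l$.

Covectors act on forms by differentiation. A monomial occurring in $W$ involves at most one of the five copies. So a monomial of $h$ involves at most two. Consequently, if $p,p',p''$ belong to three spaces $D_l$ with distinct indices, then
$$pp'p''h=0,\qquad pp'w=0\quad\text{for }w\in W\cap\mathrm{Sym}^{k-1}(P). \tag{5.2}$$
Since $h\ne0$, the first identity excludes $\dim P\le1$.

Suppose that $0\ne w\in W\cap\mathrm{Sym}^{k-1}(P)$. If three of the $p_l$ were pairwise nonproportional, their pairwise products would span $\mathrm{Sym}^2(P^*)$, and (5.2) would give $w=0$. So three of the five are proportional to a single covector $p$. Then
$$p^2w=0,\qquad p^3h=0 .$$
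Let $c\in P$ span $\ker p$.

Suppose that some $D_l$ contains a covector $p'\notin\mathbb Cp$. Then (5.2) also gives $pp'w=0$ and $p^2p'h=0$. Since $p,p'$ span $P^*$ and $k\ge3$, it follows that $pw=0$ and $p^2h=0$. Thus $w$ is a nonzero multiple of $c^{k-1}$, and $h\in c^{k-1}P\subseteq VW$. This contradicts $\Phi_1(h)=1$.

Hence every $D_l$ equals $\mathbb Cp$. So $c$ has no component in any $Y_l$, and we may take $c=b$. Write $P=\operatorname{span}\{b,v\}$ with $v\in Y_1\oplus\dots\oplus Y_5$. Then
$$h=\lambda_0b^k+\lambda_1b^{k-1}v+\lambda_2b^{k-2}v^2,\qquad w=\kappa_0b^{k-1}+\kappa_1b^{k-2}v .$$
We have $1=\Phi_1(h)=-\lambda_1\sum_{z\in\mathcal A_1}[z]v$, so $[z]v\ne0$ for some $z\in\mathcal A_1$. By (G2), the monomial $b^{k-2}z$ does not occur in $W$. Hence $\kappa_1=0$ and $b^{k-1}\in W$. This contradicts $\Phi_1(zb^{k-1})=-1$. ∎

*Proof of Proposition 5.1.* It remains to check (S2). Symmetrization maps $g+\mathcal N$ into $g+VW$, which does not contain zero by Lemma 5.3.

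Let $c_1\otimes\dots\otimes c_k\in g+\mathcal N$. Antisymmetrization in any three positions kills $g$ and $\mathcal N$. So any three of the $c_j$ are dependent, and their span $P$ has dimension at most two. Apply Lemma 5.4 to $h=c_1\cdots c_k$. ∎

## 6. Direct sums of the seed

Fix a seed $(V,W,g)$ and a rational basis $\ell_1^{k-1},\dots,\ell_m^{k-1}$ of $W$. Let $U$ have basis $u_1,\dots,u_m$, and adjoin slices as in [15]:
$$f=g+\sum_{i=1}^m\sum_{j=1}^ku_i\otimes_j\ell_i^{k-1}\in\mathrm{Sym}^k(V\oplus U).$$
By (S1), $g=a\otimes b^{\otimes(k-1)}+\sum_iv_i\otimes\ell_i^{k-1}$ with rational $v_i$. Combining $v_i$ with $u_i$ in the first position gives
$$r_{\mathbb Q}(f)\le km+1. \tag{6.1}$$

Let $F=f^{\oplus N}$. A superscript $(t)$ denotes the $t$th block. Write $\mathcal V,\mathcal W,\mathcal U$ for the direct sums of the $V^{(t)},W^{(t)},U^{(t)}$, and put
$$G=\sum_tg^{(t)},\qquad\widehat{\mathcal N}=\sum_j\mathcal V\otimes_j\mathcal W .$$
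Fix a decomposition
$$F=\sum_{\alpha=1}^{s(F)}(z_\alpha+w_\alpha)^{\otimes k},\qquad z_\alpha\in\mathcal V,\ w_\alpha\in\mathcal U .$$

### 6.1. Substitution

This step is standard; see [15, Lemma 5] and [12, Lemma 3.4]. Apply the projection onto $\mathcal U$ in position $j$ of $F$. In each other position, apply any linear map $\mathcal V\oplus\mathcal U\to\mathcal V$ that fixes $\mathcal V$. The result is always
$$\Theta_j=\sum_{t,i}u_i^{(t)}\otimes_j\big(\ell_i^{(t)}\big)^{k-1},$$
whose flattening in position $j$ is an isomorphism $\mathcal U^*\to\mathcal W$.

We choose disjoint index sets $I_1,\dots,I_k$ and linear maps $\Lambda_j:\mathcal U\to\mathcal V$ successively. At stage $j$, compute $\Theta_j$ using the maps $\Pi_{j'}(z+w)=z-\Lambda_{j'}w$ in the positions $j'<j$. The terms indexed by $I_1\cup\dots\cup I_{j-1}$ vanish, so the remaining $w_\alpha$ span $\mathcal U$. Let $I_j$ index a basis among them, and define $\Lambda_jw_\alpha=z_\alpha$ for $\alpha\in I_j$.

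Put $z_{\alpha j}=z_\alpha-\Lambda_jw_\alpha$. Let $J$ be the set of indices outside all the $I_j$, and put
$$\rho=|J|=s(F)-kmN,\qquad\delta=\rho-N .$$
Then
$$(\Pi_1\otimes\dots\otimes\Pi_k)F=\sum_{\alpha\in J}z_{\alpha1}\otimes\dots\otimes z_{\alpha k}\in G+\widehat{\mathcal N}, \tag{6.2}$$
$$\Theta_k=\sum_{\alpha\in I_k\cup J}z_{\alpha1}\otimes\dots\otimes z_{\alpha,k-1}\otimes w_\alpha. \tag{6.3}$$
The analogue of (6.3) holds in every position, so we may renumber the positions. Define
$$Q_j=\operatorname{span}\{z_{\alpha j}:\alpha\in J\},\qquad Q=Q_1+\dots+Q_k,\qquad Q_{j,t}=Q_j\cap V^{(t)} .$$

### 6.2. Localization to one block

**Lemma 6.1 (Most blocks have a rank-one residual).** *Every $Q_{j,t}$ is nonzero. In particular, $\dim Q_j\ge N$ and $\delta\ge0$. For all but at most $k\delta$ blocks $t$, the spaces $Q_{1,t},\dots,Q_{k,t}$ are lines, and their sum is a plane $P_t$ with $W^{(t)}\cap\mathrm{Sym}^{k-1}(P_t)=0$.*

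*Proof.* Fix $t$, and let $\pi_1,\dots,\pi_k:\mathcal V\to V^{(t)}$ be linear maps that fix $V^{(t)}$. Suppose that every other block is killed by all but at most one of them. An element of $W^{(t')}$ occupies $k-1\ge2$ positions, so
$$(\pi_1\otimes\dots\otimes\pi_k)(G+\widehat{\mathcal N})\subseteq g^{(t)}+\mathcal N^{(t)}. \tag{6.4}$$

If $Q_{j,t}=0$, choose $\pi_j$ to kill $Q_j$, and let the other maps be the block projection. Then (6.2) and (6.4) give $0\in g^{(t)}+\mathcal N^{(t)}$, contrary to (S2). This proves the first assertions.

Put $\delta_j=\dim Q_j-\sum_t\dim Q_{j,t}$. Since $\dim Q_j\le N+\delta$, at most $\delta-\delta_j$ blocks have $\dim Q_{j,t}\ge2$.

We choose disjoint sets of blocks $\mathcal S_1,\dots,\mathcal S_k$ successively. The image of $Q_j$ in
$$\bigoplus_{t\notin\mathcal S_1\cup\dots\cup\mathcal S_{j-1}}V^{(t)}/Q_{j,t}$$
has dimension at most $\delta_j$. Choose $\mathcal S_j$ to consist of at most $\delta_j$ of these blocks, such that the image projects injectively to them.

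Call $t$ *good* if it lies in no $\mathcal S_j$ and all the $Q_{j,t}$ are lines. At most $k\delta$ blocks are not good. Let $t$ be good. Modulo $Q_{j,t}$, the $t$-component of a vector in $Q_j$ is a linear function of its components in $\mathcal S_j$. Subtracting a lift of this function from the block projection gives a map $\pi_j$ that fixes $V^{(t)}$, kills the blocks outside $\mathcal S_j\cup\{t\}$, and sends $Q_j$ into $Q_{j,t}$.

The sets $\mathcal S_j$ are disjoint, so (6.4) applies. By (6.2), the affine space $g^{(t)}+\mathcal N^{(t)}$ meets the line $Q_{1,t}\otimes\dots\otimes Q_{k,t}$. Now apply (S2). ∎

Put $\beta=\dim\big(\mathcal W\cap\mathrm{Sym}^{k-1}(Q)\big)$.

**Lemma 6.2 (Few adjoined slices lie on $Q$).** *We have $\beta\le mk(k+1)\delta$.*

*Proof.* Put $P_t=0$ for the blocks that are not good. Each $Q_j$ has dimension at most $N+\delta$ and contains the lines $Q_{j,t}$ of at least $N-k\delta$ good blocks. Hence $\bigoplus_tP_t$ has codimension at most $k(k+1)\delta$ in $Q$. So $Q\cap V^{(t)}=P_t$ for all but at most $k(k+1)\delta$ blocks.

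Let $w=\sum_tw^{(t)}\in\mathcal W\cap\mathrm{Sym}^{k-1}(Q)$. Contracting with $k-2\ge1$ covectors of block $t$ shows that $w^{(t)}\in\mathrm{Sym}^{k-1}(Q\cap V^{(t)})$. So $w^{(t)}=0$ whenever $Q\cap V^{(t)}=P_t$. Each other block contributes at most $m$ dimensions. ∎

### 6.3. The constraint imposed by symmetry

The next lemma uses the fact that the original decomposition is symmetric. It shows that two residual factor spaces nearly coincide when $\delta$ is small.

**Lemma 6.3 (Two factor spaces).** *For any numbering of the positions,*
$$\dim(Q_1+Q_2)\le\rho+(k-3)\delta+\beta .$$

*Proof.* Put
$$\omega_\alpha=(z_{\alpha1}\otimes z_{\alpha2}-z_{\alpha2}\otimes z_{\alpha1})\otimes z_{\alpha3}\otimes\dots\otimes z_{\alpha,k-1},$$
where the last product is empty if $k=3$. Let $\mathcal B=\{i\in I_k:\omega_i\ne0\}$. We first show that $|\mathcal B|\le\beta$.

Contract the last position of (6.3) with the basis dual to $(w_i)_{i\in I_k}$. This gives a basis $(q_i)_{i\in I_k}$ of $\mathcal W$ with
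$$q_i-z_{i1}\otimes\dots\otimes z_{i,k-1}\in Q^{\otimes(k-1)} .$$
Since $q_i$ is symmetric, $\omega_i\in Q^{\otimes(k-1)}$. If $\omega_i\ne0$, this forces $z_{i1},\dots,z_{i,k-1}\in Q$, and hence $q_i\in\mathrm{Sym}^{k-1}(Q)$. Thus $|\mathcal B|\le\beta$.

Let $\mathcal U'=\operatorname{span}\{w_i:i\in\mathcal B\}$, and let $\bar w_\alpha$ be the class of $w_\alpha$ modulo $\mathcal U'$. Antisymmetrizing the first two positions of (6.3) gives
$$\sum_{\alpha\in J}\omega_\alpha\otimes\bar w_\alpha=0 .$$
Let $y_\alpha$ be the class of $z_{\alpha2}$ in $\mathcal V/Q_1$. Reducing the second position modulo $Q_1$, we obtain
$$\sum_{\alpha\in J}z_{\alpha1}\otimes X_\alpha=0,\qquad X_\alpha=y_\alpha\otimes z_{\alpha3}\otimes\dots\otimes z_{\alpha,k-1}\otimes\bar w_\alpha .$$
The space of linear relations among the $z_{\alpha1}$ has dimension $\rho-\dim Q_1$. So the $X_\alpha$ span a space of dimension at most $\rho-\dim Q_1$.

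We now bound the span of the $y_\alpha$, $\alpha\in J$, in three groups.

- Consider the indices for which all factors of $X_\alpha$ after the first are nonzero. Independent $y_\alpha$ in this group give independent $X_\alpha$. So these $y_\alpha$ span at most $\rho-\dim Q_1$ dimensions.
- For each $3\le j\le k-1$, at most $\rho-\dim Q_j\le\delta$ indices have $z_{\alpha j}=0$. These contribute at most $(k-3)\delta$ dimensions in total.
- If $\bar w_\alpha=0$, then $z_{\alpha2}-z_{\alpha1}=(\Lambda_1-\Lambda_2)w_\alpha$ lies in $(\Lambda_1-\Lambda_2)\mathcal U'$. These indices contribute at most $\beta$ dimensions.

The $y_\alpha$ span $(Q_1+Q_2)/Q_1$, so the lemma follows. ∎

### 6.4. Proof of the gap theorem

*Proof of Proposition 3.2.* In every good block, some line $Q_{j,t}$ differs from $Q_{1,t}$. After renumbering the positions, $Q_{2,t}\ne Q_{1,t}$ in at least $(N-k\delta)/(k-1)$ good blocks. Since every $Q_{1,t}$ is nonzero, Lemmas 6.2 and 6.3 give
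$$N+\frac{N-k\delta}{k-1}\le\dim(Q_1+Q_2)\le N+(k-2)\delta+mk(k+1)\delta .$$
Hence
$$N\le\big(k^2-2k+2+m(k^3-k)\big)\delta\le2mk^3\delta .$$
Since $s(F)=(km+1)N+\delta$, this and (6.1) prove the proposition with $A=km+1$ and $\eta=1/(2mk^3)$. ∎

*Proof of Theorem 3.1.* Take $f$, $A$ and $\eta$ from Proposition 3.2. Apply Proposition 3.3 with $\lambda=A+\eta$ and $\varepsilon=\eta/2$, obtaining $c$ and $N_0$. Put
$$c_k=\min\{c,\eta/(4A)\},\qquad N=\lfloor R/A\rfloor .$$
If $R_k$ is large enough, then $N_0\le N\le cn^{k-1}$. Rational points are Zariski dense, so we can choose rational maps $\varphi_1,\dots,\varphi_N$ in the open set of Proposition 3.3. The tensor $T=\sum_tf\circ\varphi_t$ satisfies $r_{\mathbb Q}(T)\le AN\le R$ and
$$s_{\mathbb C}(T)\ge\Big(A+\frac\eta2\Big)N\ge\Big(1+\frac{\eta}{2A}\Big)(R-A).$$
For $R_k$ large enough, the last quantity is at least $(1+c_k)R$. ∎

**Remark 6.4 (The number of counterexamples).** The forms $\sum_tf\circ\varphi_t$ make up an irreducible family that contains every sum of $N$ powers of linear forms. By the Alexander–Hirschowitz theorem [1], this family has dimension $\Theta(n^k)$ when $R=\lfloor c_kn^{k-1}\rfloor$. Its general member has a gap of order $n^{k-1}$. So the tensors with such a gap contain a set whose dimension is a fixed fraction of $\dim\mathrm{Sym}^k(\mathbb C^n)$.

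## 7. Conclusions

In every order $k\ge3$, the Comon rank gap can be a constant fraction of the generic rank. For real third-order tensors, this determines the largest gap in terms of essential dimension and rank excess up to constant factors. In particular, the open problem of [10] has a negative answer.

The constants obtained here are small, and we have not tried to optimize them. The tensors of Theorem 3.1 involve general linear maps, so they are not explicit. Polarization gives $s(T)\le2^{k-1}r_{\mathbb C}(T)$, while our examples give only a ratio $1+c_k$. The following question remains open.

**Open Problem 7.1.** Is $s(T)/r_{\mathbb C}(T)$ bounded by a constant independent of the order of $T$?

## References

1. J. Alexander and A. Hirschowitz, Polynomial interpolation in several variables, *J. Algebraic Geom.* 4 (1995), 201–222.
2. J. Briët and D. Castro-Silva, Random restrictions of high-rank tensors and polynomial maps, arXiv:2212.13728.
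3. E. Carlini, M. V. Catalisano and A. V. Geramita, The solution to the Waring problem for monomials and the sum of coprime monomials, *J. Algebra* 370 (2012), 5–14.
4. P. Comon, G. Golub, L.-H. Lim and B. Mourrain, Symmetric tensors and symmetric tensor rank, *SIAM J. Matrix Anal. Appl.* 30 (2008), 1254–1279.
5. K. Efremenko, A. Garg, R. Oliveira and A. Wigderson, Barriers for rank methods in arithmetic complexity, arXiv:1710.09502.
6. H. Flanders, On spaces of linear transformations with bounded rank, *J. London Math. Soc.* 37 (1962), 10–16.
7. S. Friedland, Remarks on the symmetric rank of symmetric tensors, *SIAM J. Matrix Anal. Appl.* 37 (2016), 320–337.
8. T. Karam, High-rank subtensors of high-rank tensors, arXiv:2207.08030.
9. D. Kazhdan, A. Lampert and A. Polishchuk, Schmidt rank and singularities, arXiv:2104.10198.
10. J. Li, Upper bounds on the Comon rank gap of real symmetric third-order tensors, arXiv:2610.14002.
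11. J. Li, The Comon rank gap of a third-order symmetric tensor can exceed one, arXiv:2610.01660.
12. B. Lovitz, A $27\times27\times27$ counterexample to Comon's conjecture, arXiv:2609.28292.
13. P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, *Proc. SODA* (2012).
14. W. M. Schmidt, The density of integer points on homogeneous varieties, *Acta Math.* 154 (1985), 243–296.
15. Y. Shitov, A counterexample to Comon's conjecture, *SIAM J. Appl. Algebra Geom.* 2 (2018), 428–443; erratum by J. Draisma, ibid. 8 (2024).
16. Y. Shitov, Comon's conjecture over the reals, preprint (2020).
17. Y. Shitov, Higher rank substitutions for tensor decompositions II. Comon's conjecture, preprint (2024).
18. K. Wang and A. Seigal, Lower bounds on the rank and symmetric rank of real tensors, *J. Symbolic Comput.* 118 (2023), 69–92.
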